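# Counting real algebraic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constant factors, the logarithm of the number of deformation classes of nonsingular real hypersurfaces of degree $d$ in $\mathbb P^n$, for all $n\ge2$ and $d\ge3$. For fixed $n$ the number of classes is $\exp\Theta(d^n)$. This closes the gap between $d^n$ and $d^n\log d$ left by Orevkov and Kharlamov in 2000, and is new already for plane curves. As $n\to\infty$ we find the exact asymptotics of the logarithm, uniformly in $d$. For example, real cubics, projective or affine, form $2^{(1/6+o(1))n^4}$ deformation classes.

## 1. Introduction

The first part of Hilbert's sixteenth problem, in its modern form, asks for the classification of nonsingular real hypersurfaces up to isotopy and up to deformation (rigid isotopy). For hypersurfaces of degree $d$ in $\mathbb P^n$, let

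- $\mathsf H(n,d)$ be the number of homotopy types of their real loci;
- $\mathsf I(n,d)$ be the number of isotopy types of their real loci in $\mathbb{RP}^n$;
- $\mathsf D(n,d)$ be the number of deformation classes, that is, of components of the complement of the discriminant;
- $\mathsf A(n,d)$ be the number of deformation classes of nonsingular affine hypersurfaces transversal to the hyperplane at infinity.

Then $\mathsf H\le\mathsf I\le\mathsf D\le\mathsf A$. Throughout, $n\ge2$, $d\ge3$, and
$$N=\binom{n+d}{n},\qquad \Delta=(n+1)(d-1)^n,\qquad \mu=\min(n,d).$$
Thus $N$ is the number of coefficients and $\Delta$ is the degree of the discriminant.

### Previous results

Classifications exist only for small $n$ and $d$. For cubics, $\mathsf D(2,3)=2$ and $\mathsf D(3,3)=5$ are classical, threefolds were classified by Krasnov [Kr], and fourfolds by Finashin and Kharlamov [FK1, FK2]. Finashin and Kharlamov also proved $\mathsf A(3,3)=15$ [FK3]. No classification of cubics is known in higher dimensions.

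The asymptotic problem was posed by Orevkov and Kharlamov. They proved [OK, Propositions 1, 2, 10, 11] that, for fixed $n$ and large $d$,
$$c_n d^n\le\log\mathsf I(n,d)\le\log\mathsf D(n,d)\le C_n d^n\log d. \tag{1}$$
They removed the logarithm for $\mathsf I(2,d)$, where isotopy types are trees, and for hypersurfaces obtained by combinatorial patchworking. They noted that improving the general upper bound requires a finer analysis of the discriminant [OK, §2.4]. To my knowledge, (1) has remained the best estimate of the order of growth of $\log\mathsf D$ for every $n\ge2$, and of $\log\mathsf I$ for every $n\ge3$; compare [LS, §4.3].

For fixed $d$, the Milnor–Thom inequality gives $\log\mathsf D=O(n^{d+1})$. I know of no earlier lower bound of this order.

### New results

**Theorem 1.** *(a) For all $n\ge2$ and $d\ge3$,*
$$\mathsf A(n,d)\le\left(\frac{6e\,(2n+1)\,(6d)^n}{N}\right)^{N}.$$
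*Consequently, for fixed $n$, each of $\log\mathsf I$, $\log\mathsf D$ and $\log\mathsf A$ has order exactly $d^n$.*

*(b) Let $L$ be a very ample real line bundle on a nonsingular real projective variety of dimension $n$. The nonsingular real members of $|dL|$ form at most $\exp O(d^n)$ deformation classes.*

The consequence in (a) follows from $N\ge d^n/n!$ and the lower bound in (1). For instance, plane curves of degree $d$ have fewer than $6000^{(d+1)(d+2)/2}$ rigid isotopy classes.

**Theorem 2.** *As $n\to\infty$, uniformly in $d\ge3$,*
$$\log\mathsf H(n,d)\sim\log\mathsf I(n,d)\sim\log\mathsf D(n,d)\sim\log\mathsf A(n,d)\sim N\log\frac{\Delta}{N}.$$
*For fixed $d$ this is asymptotic to $n^{d+1}\log(d-1)/d!$. For cubics, all four numbers are $2^{(1/6+o(1))n^4}$.*

So, on the logarithmic scale, the discriminant has as many chambers as a generic arrangement of $\Delta$ hyperplanes in $\mathbb R^N$.

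**Corollary 3.** *There are absolute constants $c,C>0$ such that, for all $n\ge2$ and $d\ge3$,*
$$c\,Nn\log\mu\le\log\mathsf I(n,d)\le\log\mathsf D(n,d)\le\log\mathsf A(n,d)\le C\,Nn\log\mu .$$

**Corollary 4.** *For fixed $n$, the algebraic subsets of $\mathbb{RP}^n$, singular or not, defined by any number of equations of degree at most $d$ have at most $\exp O(d^n)$ homotopy types.*

The general theorem of Basu and Vorobjov [BVo] gives $\exp O(d^n\log d)$ here.

### Method and credits

For Theorem 1 we select an extremal form in each chamber. It is pinned down by $k\le N$ contact points. We count the resulting configurations by Bézout's theorem on a product of Veronese cones, and then divide by $k!$ because the contact points are unordered. This division removes the logarithm. The result is an analogue of Warren's sign-pattern bound [Wa] for a continuum of inequalities. Making a critical locus finite by adding high powers of the variables is a standard device [BPR].

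For Theorem 2 we construct hypersurfaces with many local switches, controlled by the signs of a polynomial, and recover these signs from the topology of the real locus. The sign counts are related to the enumeration of polynomial threshold functions [BVe, An]; we prove the versions we need. Section 5 uses Chmutov's sums of Chebyshev polynomials, and Newman's idea [Ne] of compressing a complex with prescribed torsion by colouring its vertices.

## 2. The upper bound

Identify the space of real forms of degree $d$ in $n+1$ variables with $\mathbb R^N$. Scalar products are extended bilinearly over $\mathbb C$. Let $U$ be the open cone of forms $f$ such that neither $f$ nor its restriction to the hyperplane at infinity has a nonzero real critical point.

Since $d\ge3$, being singular at two given distinct points of $\mathbb P^n$ imposes $2(n+1)$ independent linear conditions. Pairs of conjugate imaginary points depend on $2n$ real parameters. So the forms with an imaginary singular point make up a semialgebraic set of codimension at least two. The same holds for the restriction to infinity. Removing these sets disconnects no component of $U$, so $\mathsf A(n,d)\le b_0(U)$.

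### Step 1. A closed set meeting every component

Let $\alpha$ run over the $2n+1$ standard affine charts of $\mathbb P^n$ and of the hyperplane at infinity. Let $G_\alpha(x,f)$ be the gradient of the form $f$, respectively of its restriction, at the point with affine coordinates $x$ in the chart $\alpha$. We take $x\in\mathbb R^n$ in both cases, ignoring the last coordinate in the second. The map $G_\alpha$ is linear in $f$ and has degree at most $d-1$ in $x$. Put
$$P_\alpha(x,f)=\langle G_\alpha(x,f),G_\alpha(x,f)\rangle+x_1^{2d}+\dots+x_n^{2d}-(n+1),$$
$$K=\{f\in\mathbb R^N:\ P_\alpha(x,f)\ge0\ \text{ for all }\alpha\text{ and all }x\in\mathbb R^n\}.$$

The set $K$ is closed. If $f\in K$, then $|G_\alpha|\ge1$ on the cube $[-1,1]^n$. These cubes cover the two real projective spaces, so $K\subset U$. Outside the compact set $\{\sum x_i^{2d}\le n+1\}$ we have $P_\alpha>0$ for every real $f$. Hence, if $f\in U$, then $tf\in K$ for large $t$. So each component of $U$ meets $K$ in a nonempty closed subset of $\mathbb R^N$.

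The added powers give the following property.

$(*)$ *For every $f\in\mathbb C^N$, the polynomial $P_\alpha(\cdot,f)$ has finitely many critical points in $\mathbb C^n$.*

Indeed, $\partial P_\alpha/\partial x_i=2d\,x_i^{2d-1}+{}$terms of lower degree. So the quotient ring by these derivatives is finite-dimensional.

### Step 2. An extremal form in each component

Fix $a\in\mathbb R^N$, to be chosen in Step 3. For each component $\mathcal C$ of $U$, choose a point $f\in K\cap\mathcal C$ nearest to $a$. Call a real pair $(\alpha,x)$ *active* if $P_\alpha(x,f)=0$. An active $x$ minimizes $P_\alpha(\cdot,f)$, so by $(*)$ there are finitely many active pairs.

We claim that $f-a$ lies in the convex cone generated by the gradients $\nabla_fP_\alpha(x,f)$ at the active pairs. Otherwise, Farkas' lemma gives a vector $h$ with $\langle f-a,h\rangle<0$ and $\langle\nabla_fP_\alpha,h\rangle\ge0$ at all active pairs. We have
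$$\langle\nabla_fP_\alpha,f\rangle=2|G_\alpha|^2>0,$$
so after adding a small positive multiple of $f$ to $h$, all these inequalities are strict. Then $f+th\in K$ for small $t>0$: the defining inequalities hold near the active pairs because of the positive first derivative, and elsewhere by compactness. The point $f+th$ lies in $\mathcal C$ and is closer to $a$, a contradiction.

By Carathéodory's theorem, $f-a$ is a positive combination of $k\le N$ linearly independent active gradients. We obtain charts $\alpha_1,\dots,\alpha_k$ and a solution $(f,x^1,\dots,x^k,\lambda_1,\dots,\lambda_k)$ of
$$P_{\alpha_i}(x^i,f)=0,\qquad \nabla_xP_{\alpha_i}(x^i,f)=0\qquad(1\le i\le k), \tag{2}$$
$$f-a=\sum_{i=1}^k\lambda_i\nabla_fP_{\alpha_i}(x^i,f). \tag{3}$$
Call a solution *good* if all $\lambda_i\ne0$ and the $k$ gradients in (3) are linearly independent.

Our solution is good. In particular the pairs $(\alpha_i,x^i)$ are distinct. Permuting the indices therefore gives $k!$ distinct pairs consisting of a list of charts and a good solution. Different components give different forms $f$.

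### Step 3. For generic $a$, good solutions are isolated

Fix $k\le N$ and $\alpha_1,\dots,\alpha_k$. Let $M\subset\mathbb C^N\times(\mathbb C^n)^k$ be defined by (2); it does not depend on $a$. By $(*)$, the projection $\pi:M\to\mathbb C^N$ has finite fibres. By generic smoothness and induction on dimension, $M$ is a finite union of smooth irreducible locally closed subvarieties $M'$ on each of which $\pi$ is an immersion. The vector bundle
$$E'=\{(z,\nu)\in M'\times\mathbb C^N:\ \nu\perp d\pi(T_zM')\}$$
has dimension exactly $N$. So the morphism $E'\to\mathbb C^N$, $(z,\nu)\mapsto\pi(z)-\nu$, has finite fibres outside a proper algebraic subset of $\mathbb C^N$. Choose $a\in\mathbb R^N$ outside these subsets, for all the finitely many choices of $k$, the charts and $M'$.

Differentiate the identity $P_{\alpha_i}(x^i,f)=0$ along $M'$. Since $\nabla_xP_{\alpha_i}=0$ there, we get $\nabla_fP_{\alpha_i}\perp d\pi(T_zM')$. Thus a solution of (3) with $z=(f,x^1,\dots,x^k)\in M'$ gives a point $(z,f-a)\in E'$ in the fibre over $a$.

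It follows that only finitely many $z$ occur in complex solutions of (2)–(3). For a good solution, $z$ determines the $\lambda_i$. Hence good solutions are isolated in the complex solution set.

### Step 4. Counting

We use the Bézout inequality [He]: the intersection of an affine variety of degree $\delta$ with hypersurfaces of degrees $\delta_1,\dots,\delta_s$ has at most $\delta\delta_1\cdots\delta_s$ irreducible components.

Let $Y$ be the affine cone over the Veronese embedding of $\mathbb P^n$ by forms of degree $2d$. It has degree $(2d)^n$. The map
$$(\lambda,x)\mapsto y=(\lambda x^\gamma)_{|\gamma|\le2d}$$
identifies $\mathbb C^*\times\mathbb C^n$ with an open subset of $Y$. Multiply the equations (2) by $\lambda_i$, and pass from $(\lambda_i,x^i)$ to $y^i\in Y$.

The $(n+1)k$ equations (2) become linear in $y^i$ and at most quadratic in $f$, so they have degree at most 3. The $N$ equations (3) have degree at most 2. Good solutions remain isolated points of the resulting subset of $\mathbb C^N\times Y^k$. So, for each list of charts, there are at most $(2d)^{nk}3^{(n+1)k}2^N$ good solutions.

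There are $(2n+1)^k$ lists of charts. Put $B=3(2n+1)(6d)^n$, and note that $B\ge N$. Dividing by $k!$, as Step 2 allows, we get
$$b_0(U)\le2^N\sum_{k=0}^N\frac{B^k}{k!}\le2^N\Big(\frac BN\Big)^N\sum_{k=0}^N\frac{N^k}{k!}\le\Big(\frac{2eB}{N}\Big)^N .$$
This proves Theorem 1(a).

### Proof of Theorem 1(b)

Embed the variety $X$ in $\mathbb P^r$ by $L$, with real coordinate hyperplanes transversal to $X$. For large $d$, sections of $dL$ are restrictions of forms, and they separate 1-jets at pairs of points. So it again suffices to count components of the set $U$ of sections without real singular points. In this proof $N=O(d^n)$ denotes the dimension of the space of sections.

On each chart $X_\alpha\subset\mathbb C^r$ fix real polynomial vector fields $\xi_1,\dots,\xi_s$ tangent to $X_\alpha$ and spanning its tangent spaces. Put
$$G_\alpha=(f,\xi_1f,\dots,\xi_sf),\qquad P_\alpha=\langle G_\alpha,G_\alpha\rangle+\phi_\alpha-c .$$
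Here $\phi_\alpha$ is a generic positive definite form of degree $2d+O(1)$, greater than $2\deg_xG_\alpha$, and $c$ exceeds the maximum of $\phi_\alpha$ on $[-1,1]^r$.

Property $(*)$ holds on $X_\alpha$. Indeed, a curve of critical points would lie in the singular locus of a level hypersurface of $P_\alpha$, and its closure would meet infinity. But by Bertini's theorem $\phi_\alpha$ cuts out a nonsingular divisor on the hyperplane section at infinity, so every level hypersurface is nonsingular at infinity.

Steps 1–3 now apply, with the equations $\xi_jP_\alpha=0$ in place of $\nabla_xP_\alpha=0$. In Step 4, use the cone over the image of $X$ under the Veronese map of order $2d+O(1)$. This cone has degree $O(d^n)$, and there are $O(1)$ equations per contact point. The bound becomes $2^N\sum_kB^k/k!\le2^Ne^B$ with $B=O(d^n)$. ∎

## 3. Tools for the lower bounds

We use two standard facts.

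**(F1)** Let $\psi\ge0$ be a continuous semialgebraic function on a compact semialgebraic set. For small $\varepsilon>0$, the inclusion $\psi^{-1}(0)\subset\psi^{-1}[0,\varepsilon]$ is a homotopy equivalence. This follows from the triangulability of semialgebraic functions [Sh].

**(F2)** A real form can be perturbed slightly to define a hypersurface nonsingular over $\mathbb C$. Components of its real locus that contain no singular point persist up to isotopy, and no new components appear if there are no real singular points.

Let $S$ be a finite set and $W$ a space of real polynomials, containing the constants, evaluated on $S$. Call $J\subset S$ *independent* if the evaluations at the points of $J$ are linearly independent on $W$.

**Lemma 5.** *Suppose every independent set of size less than $r$ can be enlarged by one point, remaining independent, in at least $L$ ways. Let $b:S\to\mathbb R$ be injective and put $\theta(v)=1/(a-b(v))$. For all but finitely many $a\in\mathbb R$, at least $(L/r)^r$ vectors in $\{+,-\}^S$ have the form*
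$$\big(\operatorname{sign}(g(v)-\theta(v))\big)_{v\in S},\qquad g\in W .$$

*Proof.* Each minimal dependent set gives a relation $\sum c_vg(v)=0$ on $W$. The rational function $\sum c_v/(a-b(v))$ of $a$ is nonzero, because its poles are distinct. Choose $a$ outside the zeros and poles of all these functions. Then the hyperplanes $\{g:g(v)=\theta(v)\}$, $v\in J$, have a common point if and only if $J$ is independent.

By Zaslavsky's formula [Za], an affine arrangement has $\sum_J(-1)^{|J|-\operatorname{rank}J}$ regions, where $J$ runs over the subfamilies with a common point. Here this is the number of independent sets, which is at least $L^r/r!$. ∎

Finally, the inequalities $\big(\frac{n+d}{n}\big)^n\le N\le\big(\frac{e(n+d)}{n}\big)^n$ give, with absolute implied constants,
$$\log(d^n/N)=n\log\mu+O(n),\qquad \log(\Delta/N)=n\log\mu+O(n). \tag{4}$$

## 4. The lower bound when $n$ and $d$ are both large

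**Proposition 6.** *As $\mu\to\infty$, $\ \log\mathsf H(n,d)\ge(1-o(1))\,Nn\log\mu$.*

We puncture chosen top cells of a product of graphs, and detect the punctures by cup products.

### A product of graphs

Put $s=\lfloor d/4\rfloor-1$. Split the $n$ affine coordinates into $m=\lfloor n/2\rfloor$ consecutive blocks of size 2 or 3. In the $i$-th block, with coordinates $t_1,\dots,t_k$, let $\Gamma_i$ be the union of the lines parallel to the axes through the points of
$$\{\tfrac12,\tfrac32,\dots,s+\tfrac12\}\times\{0,1,\dots,s\}^{k-1}.$$
This is a connected graph with at most $d^3$ bounded edges. If $p_j(t_j)$ is the monic polynomial of degree $s+1$ vanishing on the $j$-th factor, then $\Gamma_i$ is the zero set of $\sum_{j<l}p_j^2p_l^2$. Summing over the blocks gives a polynomial $\Pi\ge0$ of degree at most $d$ with zero set $\Gamma=\Gamma_1\times\dots\times\Gamma_m$. Let $\Gamma^b$ be the union of the bounded cells of $\Gamma$.

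Call an edge of $\Gamma_i$ *marked* if its midpoint lies in $\{1,\dots,s\}^k$. Marked edges are parallel to the first axis of their block. Let $S=\{1,\dots,s\}^n$. Each $v\in S$ is the centre of an $m$-cell $e_1\times\dots\times e_m$ whose factors are marked.

### Many sign vectors

Let $W$ be spanned by the monomials of degree at most $d$ with all exponents at most $s/2$, and put $r=\dim W$. Among all $N$ monomials of degree at most $d$, the proportion divisible by $x_j^h$ is
$$\prod_{i=0}^{h-1}\frac{d-i}{n+d-i}\le(1+n/d)^{-h}.$$
For $d\ge40$ we have $s/2\ge d/10$, and $(1+n/d)^d$ increases with $d$. So $r\ge N\big(1-n(1+n/20)^{-2}\big)$, and $r\sim N$.

By induction on the number of variables, a nonzero $g\in W$ is nonzero at no fewer than $(s/2)^n$ points of $S$. Some nonzero $g\in W$ vanishes on any given set of fewer than $r$ points. So Lemma 5 applies with $L=(s/2)^n$.

Choose $c\in[1,s]^n$ so that $b(v)=|v-c|^2$ is injective on $S$. Choose $a$ as in Lemma 5, and so large that the ball $B=\{|x-c|^2\le a\}$ contains $[0,s+1]^n$ in its interior. By (4), the number $\Sigma$ of sign vectors satisfies
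$$\log\Sigma\ge r\log\frac{(s/2)^n}{N}=(1-o(1))\,Nn\log\mu. \tag{5}$$

### Puncturing the cells

Fix $g\in W$ with $g\ne\theta$ at every point of $S$. Let $\Gamma_g\subset\Gamma^b$ be the subcomplex obtained by deleting the open $m$-cells centred at those $v\in S$ for which $g(v)<\theta(v)$.

Put $p(x)=\prod_{j=1}^s(x-j)$. For small $t>0$ consider the polynomial
$$\varphi=-(a-|x-c|^2)\sum_{j=1}^np(x_j)^2+2t\,p(x_1)-t^2g(x),$$
of degree at most $d$. Let $B'$ be the ball concentric with $B$ of twice the radius, so that $\varphi>0$ on $\partial B'$. We claim that
$$Y:=\Gamma\cap B'\cap\{\varphi\le0\}\ \simeq\ \Gamma_g .$$

For $t=0$ we have $\{\varphi\le0\}=B$, and $\varphi$ vanishes only on $\partial B$ and on $S$. So it suffices to examine neighbourhoods of these two sets.

The straight-line retraction of $\Gamma$ onto $\Gamma^b$, which shrinks the unbounded edges, crosses $\partial B$ transversally inwards. For small $t$ the same holds for the perturbed sphere. Hence $Y$ deformation retracts onto $Y\cap\Gamma^b$.

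Near $v\in S$, the values of $p$ on the first coordinates of the blocks are local coordinates $\rho=(\rho_1,\dots,\rho_m)$ on $\Gamma$. In these coordinates
$$\varphi|_\Gamma=-\big(\theta(v)^{-1}+O(|\rho|)\big)|\rho|^2+2t\rho_1-t^2g .$$
For small $t$, this function is strictly concave on a fixed small ball and negative on its boundary. Its maximum is $t^2(\theta(v)-g(v))+O(t^3)$. So $\{\varphi>0\}$ removes one open ball from the cell if $g(v)<\theta(v)$, and removes nothing otherwise. This proves the claim.

### Passing to a hypersurface

On $B'$ put $\psi=\frac12\big(\varphi+\sqrt{\varphi^2+4\Pi}\big)$. This function is nonnegative, continuous and semialgebraic. It is smooth where it is positive, and its zero set is $Y$. For $\varepsilon>0$,
$$\Pi+\varepsilon\varphi-\varepsilon^2=(\psi-\varepsilon)(\psi-\varphi+\varepsilon),$$
and the second factor is positive.

For small $\varepsilon$, Sard's theorem and (F1) show that $\Omega=\{\psi\le\varepsilon\}$ is a compact smooth $n$-manifold in the interior of $B'$, homotopy equivalent to $\Gamma_g$. Its boundary $X_g$ is the regular zero set in $B'$ of the polynomial $\Pi+\varepsilon\varphi-\varepsilon^2$, which has degree at most $d$.

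Use coefficients $\mathbb F_2$. Since $m\le n-3$, Lefschetz duality gives $H^j(\Omega,X_g)=0$ for $j\le2$. So $X_g$ is connected and, as $m\ge3$,
$$H^1(X_g)=H^1(\Gamma_g)=H^1(\Gamma),\qquad \dim H^1(X_g)\le nd^3 .$$
The Mayer–Vietoris sequence of $\mathbb R^n$ cut along $X_g$ shows that $H^m(\Omega)\to H^m(X_g)$ is injective. By (F2), $X_g$ is diffeomorphic to a component of a nonsingular real hypersurface of degree $d$.

### Recovering the signs

For a marked edge $e$ of $\Gamma_i$, let $\omega_e\in H^1(\Gamma)$ be the pull-back of the class of the cochain dual to $e$. If $v\in S$ is the centre of $e_1\times\dots\times e_m$, then $\omega_{e_1}\cdots\omega_{e_m}$ is represented by the cochain dual to that cell. If the cell is deleted, this product vanishes on $\Gamma_g$.

Suppose the cell is not deleted. Each $e_i$ lies on a circle in $\Gamma_i$ containing no other marked edge: close it up through the parallel edge on the line $t_2=\dots=t_k=0$. The product of these circles meets $S$ only at $v$, so it is a torus in $\Gamma_g$. The class $\omega_{e_1}\cdots\omega_{e_m}$ is nonzero on this torus, and hence nonzero on $X_g$.

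Thus the sign vector of $g$ is determined by the ring $H^*(X_g)$ together with the list of classes $\omega_e$. This list consists of at most $nd^3$ elements of a group of order at most $2^{nd^3}$. So each homotopy type of $X_g$ accounts for at most $2^{n^2d^6}$ sign vectors. A real hypersurface of degree $d$ has at most $(2d)^{n+1}$ components [Mi]. Therefore
$$\mathsf H(n,d)\ge\Sigma\cdot2^{-n^2d^6}(2d)^{-n-1}.$$
For $\mu\ge9$ we have $N\ge\binom{n+d}{9}$, so $n^2d^6=o(N)$. Now (5) proves Proposition 6. ∎

## 5. The lower bound in fixed degree

**Proposition 7.** *For fixed $d\ge3$ and $n\to\infty$,*
$$\log\mathsf H(n,d)\ge(1-o(1))\,\frac{n^{d+1}\log(d-1)}{d!}.$$

In this section homology has integer coefficients, and implied constants depend only on $d$. We label the nodes of a Chebyshev hypersurface by distinct torsion groups, at the cost of only $O(\sqrt n)$ variables.

Put $q=d-1$. The Chebyshev polynomial $T_d$ has $q$ nondegenerate real critical points $\tau_0,\dots,\tau_{q-1}$. Its value is $1$ at the maxima and $-1$ at the minima. For large $m$, let $\Lambda=\{\tau_0,\dots,\tau_{q-1}\}^m$. For $v=(\tau_{j_1},\dots,\tau_{j_m})\in\Lambda$ put
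$$\kappa(v)=\sum_{i=1}^mj_iq^{i-1}.$$
This is a bijection from $\Lambda$ to $\{0,\dots,q^m-1\}$.

### 5.1. Torsion labels

**Lemma 8.** *There are $O(\sqrt m)$ polynomials $R_j(x,u)$ of degree at most $d-1$, in $x\in\mathbb R^m$ and $O(\sqrt m)$ further variables $u$, with the following property. For every $v\in\Lambda$, the equations $R_j(v,u)=0$ cut out transversally a nonempty compact manifold $Z_v$, and*
$$\operatorname{Tors}H_1(Z_v)\cong\operatorname{Tors}\big(\mathbb Z/\kappa(v)\big).$$

*Proof.* **A complex with $O(m)$ vertices.** Take disjoint oriented circles $A_1,\dots,A_m,B_0,\dots,B_m$, with union $C$. Attach the following oriented surfaces by covering maps of their boundary circles:

- annuli imposing the homology relations $A_{i+1}=qA_i$;
- discs imposing $B_0=0$ and $B_m=0$;
- for $1\le i\le m$ and $0\le j<q$, a pair of pants $\Sigma_{ij}$ (an annulus if $j=0$) imposing $B_i=B_{i-1}+jA_i$.

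Triangulate the resulting 2-complex $K$ with $O(1)$ simplices in each piece, so that each $\Sigma_{ij}$ has an edge $e_{ij}$ whose closed star lies in its interior. For $v=(\tau_{j_1},\dots,\tau_{j_m})$, obtain $K_v$ by deleting the open stars of all $e_{ij}$ with $j\ne j_i$. This punctures the corresponding surfaces.

The group $H_1(K_v,C)$ is free, and $H_2(K_v,C)$ is freely generated by the unpunctured surfaces. The cokernel of $H_2(K_v,C)\to H_1(C)$ is generated by $A_1$, with the single relation $\kappa(v)A_1=0$. Hence $\operatorname{Tors}H_1(K_v)\cong\operatorname{Tors}(\mathbb Z/\kappa(v))$.

**Compression to $O(\sqrt m)$ vertices.** Number the vertices of $K$ by $1,\dots,M$ in order of the index $i$ of their pieces. Then $M=O(m)$, and the numbers of adjacent vertices differ by at most some $b=O(1)$. Choose distinct primes $p_0,\dots,p_{2b}$ greater than $\sqrt M$ and of size $O(\sqrt M)$. Give vertex $t$ the colour
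$$(\rho,\ t\bmod p_\rho),\qquad\text{where }\rho=t\bmod(2b+1).$$
There are $k_0=O(\sqrt m)$ possible colours, and we may assume $k_0\ge6$.

Adjacent vertices $t,t'$ have $\rho\ne\rho'$. Their two colours determine $t-t'$, hence $t$ modulo $p_\rho p_{\rho'}$, hence $t$ and $t'$. So the colouring is a simplicial map onto a complex $\bar K$ on the set of colours, and it is injective on edges and on triangles. Let $\bar K_v$ be the image of $K_v$. These two complexes have the same boundary map from 2-chains to 1-chains, and therefore the same torsion in $H_1$.

**Realization in a sphere.** Let $O_v$ be the set of unit vectors $s\in\mathbb R^{k_0}$ whose support is a simplex of $\bar K_v$. This is the 2-complex obtained from $\bar K_v$ by doubling its vertices one at a time. Each doubling attaches a cone over the link of a vertex. The link is a graph, and it contracts inside the star of that vertex. Up to homotopy, each doubling therefore adds the suspension of a graph as a wedge summand. So $H_1(O_v)$ again has the required torsion.

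Put $\sigma_a=s_a^2$ and $\sigma^I=\prod_{a\in I}\sigma_a$. Let $c_j$ be the polynomial of degree at most $d-2$ that equals $0$ at $\tau_j$ and $1$ at the other critical points. Write $\bar e_{ij}$ for the image of $e_{ij}$, and define
$$h(x,s)=\sum_{\substack{I\notin\bar K\\ 1\le|I|\le3}}\sigma^I+\sum_{i,j}c_j(x_i)\,\sigma^{\bar e_{ij}}+\sum_{|I|=4}\sigma^I .$$
On the unit sphere, $h(v,\cdot)$ is nonnegative with zero set $O_v$. Choose a small $\eta>0$ that is a regular value for every $v\in\Lambda$. By (F1), the manifold $\{|s|=1,\ h(v,s)\le\eta\}$ is homotopy equivalent to the 2-complex $O_v$. Its dimension is at least 5, so by Lefschetz duality its boundary has the same $H_1$. This boundary will be $Z_v$.

**Lowering the degree.** The first two sums in $h$ can be written together as $\sum_a\sigma_aw_a$, where each $w_a$ is a polynomial in $(x,\sigma)$ of degree at most $d-1$. The last sum is the term $E_{k_0,4}$ of the recursion for elementary symmetric functions,
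$$E_{a,j}=E_{a-1,j}+\sigma_aE_{a-1,j-1}\qquad(1\le j\le4).$$
Take the $s_a,\sigma_a,w_a,E_{a,j}$ as the variables $u$. As equations take the definitions of $\sigma_a,w_a,E_{a,j}$, together with
$$|s|^2=1,\qquad \sum_a\sigma_aw_a+E_{k_0,4}=\eta .$$
There are $O(k_0)$ variables and equations, and all degrees are at most $d-1$. Each added variable is a polynomial in $x$ and the earlier variables. So, for $x=v$, the system cuts out a copy of the boundary above transversally. ∎

### 5.2. Many sign vectors

Call $v\in\Lambda$ *prime* if $\kappa(v)$ is a prime number greater than $q^m/2$. By the prime number theorem there are at least $c\,q^m/m$ such points, for some $c>0$.

The function $\sum T_d(x_i)$ has critical set $\Lambda$ and takes $m+1$ values there. The value determines the Morse index. So we can choose a constant and a sign in
$$P(x)=\pm\Big(\sum_{i=1}^mT_d(x_i)-\text{const}\Big)$$
such that:

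- all points of $S=\Lambda\cap\{P=0\}$ have the same Morse index $\iota\le m/2$;
- the set $S'$ of prime points in $S$ has at least $q^m/m^3$ elements.

Let $W$ be the space of all polynomials of degree at most $d$ in $x\in\mathbb R^m$.

**Lemma 9.** *There is an integer $r\sim m^d/d!$ such that every $J\subset\Lambda$ with $|J|\ge q^m/(2m^3)$ contains an independent subset of size $r$.*

*Proof.* Fix a monomial order. Call a monomial *standard* if it is not the leading monomial of a polynomial vanishing on $J$. The standard monomials form a basis of the functions on $J$. Their exponents are less than $q$, and every divisor of a standard monomial is standard.

Take a maximal family of nonstandard squarefree monomials of degree $d$ in pairwise disjoint sets of variables, and let $t$ be its size. A random monomial with exponents in $\{0,\dots,q-1\}$ is divisible by each member with probability $(1-1/q)^d\ge2^{-d}$. These events are independent. Hence $|J|\le q^m(1-2^{-d})^t$, and $t=O(\log m)$.

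By maximality, all $\binom{m-dt}{d}$ squarefree monomials of degree $d$ in the remaining variables are standard. They are therefore linearly independent on $J$. ∎

By Lemma 9, fewer than $q^m/(2m^3)$ evaluations lie in the span of any independent set of size less than $r$. So Lemma 5 applies to $S'$ with $L=q^m/(2m^3)$. Choose a linear function $\ell$ injective on $\Lambda$, and a suitable $a\notin\ell(\Lambda)$, and put $\theta=1/(a-\ell)$. The number $\Sigma$ of sign vectors of $g-\theta$ on $S'$, for $g\in W$, then satisfies
$$\log\Sigma\ge(1-o(1))\,\frac{m^{d+1}\log q}{d!}. \tag{6}$$
Each of these vectors is realized by some $g$ with $g\ne\theta$ at every point of $S$.

### 5.3. A hypersurface singular exactly along the labels

Enlarge the system of Lemma 8 twice. First add a variable $w$ and the equation $(a-\ell(x))w=1$. Then add one more variable and the equation
$$R_0:=|u|^{2\lfloor(d-1)/2\rfloor}-\varrho^{2\lfloor(d-1)/2\rfloor}=0,$$
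where $u$ now denotes all the auxiliary variables and $\varrho$ is large. This replaces each $Z_v$ by two copies of itself.

Keep the notation $R_j$ and $Z_v$ for the enlarged system, which has $l$ equations in $k$ variables $u$, with $k,l=O(\sqrt m)$. It is still transversal, $w=\theta(v)$ on $Z_v$, and
$$\operatorname{Tors}H_1(Z_v)\cong\operatorname{Tors}\big(\mathbb Z/\kappa(v)\big)^{\oplus2}. \tag{7}$$

Given a large $n$, choose $m=n-O(\sqrt n)$ so that $l':=n-m-k-l\ge l+2$. Use affine coordinates
$$(x,u,y,z)\in\mathbb R^m\times\mathbb R^k\times\mathbb R^l\times\mathbb R^{l'}=\mathbb R^n .$$
Put $\beta(u)=0$ if $d$ is odd, and $\beta(u)=(|u|^2-\varrho^2)^2|u|^{d-4}$ if $d$ is even. Define the polynomial of degree $d$
$$F=\lambda^2P(x)+\sum_j\big(2y_jR_j(x,u)-y_j^2\big)+\beta(u)+|z|^2+\sum_jt_jy_j^d+\sum_jt_j'z_j^d .$$
We first choose $\lambda$ large, and then $(t,t')$ small and generic.

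*The real singular locus of the projective hypersurface $\{F=0\}$ is the union, over $v\in S$, of the manifolds $\{x=v,\ u\in Z_v,\ y=z=0\}$.* We denote these manifolds also by $Z_v$. There are three cases to check.

- Outside the projective subspace $\{y=z=0\}$, the monomials $y_j^d,z_j^d$ have no common zero. By Sard's theorem, there are no singular points there for generic $(t,t')$.
- At affine points with $y=z=0$, the $y$-derivatives give $R_j=0$ for all $j$. Then $\beta$ and $\nabla\beta$ vanish. The remaining conditions are $\nabla P=0$ and $P=0$, as claimed.
- At infinity with $y=z=0$, the $x$-derivatives of the leading form of $F$ give $x=0$. Its $y_0$-derivative, if $d$ is odd, or its $u$-derivatives, if $d$ is even, give $u=0$. So there are no singular points there.

### 5.4. The two local smoothings

Fix $v\in S$ and substitute $x=v+\xi/\lambda$. As $\lambda\to\infty$ and $(t,t')\to0$, the polynomial $F$ converges, with all derivatives on compact sets, to
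$$\Phi_v=Q_v(\xi)-|y-R(v,u)|^2+|z|^2+\psi_v(u),\qquad \psi_v(u)=|R(v,u)|^2+\beta(u).$$
Here $Q_v$ is a nondegenerate quadratic form of index $\iota$. The polynomial $\psi_v$ is proper and nonnegative, and its zero set $Z_v$ is a nondegenerate critical manifold. After a global change of coordinates,
$$\Phi_v=-|\eta_-|^2+|\eta_+|^2+\psi_v(u),\qquad \eta_-\in\mathbb R^\nu,\quad\eta_+\in\mathbb R^{\nu'},$$
where $\nu=\iota+l$ and $\nu'=m-\iota+l'\ge\nu+2$. These numbers do not depend on $v$.

Choose $c>0$ so that $\psi_v$ has no critical value in $(0,2c]$. For large $L$ put
$$\Omega_v=\{|\eta_-|^2+|\eta_+|^2+\psi_v\le2L\},\qquad V_v^\pm=\Omega_v\cap\{\Phi_v=\pm c\}.$$

**Lemma 10.** *We have $H_\nu(\partial V_v^\pm)=H_{\nu+1}(\partial V_v^\pm)=0$, and*
$$H_{\nu+1}(V_v^+)\cong H_1(Z_v),\qquad H_{\nu+1}(V_v^-)=0.$$

*Proof.* The polynomial $\psi_v$ has finitely many critical values. So, for $|b|\le2c$ and all large $L$, the level $\{\Phi_v=b\}$ meets $\partial\Omega_v$ transversally in
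$$\{|\eta_-|^2=L-b/2\}\times\{|\eta_+|^2+\psi_v=L+b/2\}.$$
The first factor is $S^{\nu-1}$. The second bounds a compact manifold that is a deformation retract of $\mathbb R^{\nu'+k}$. It is therefore a homology sphere, of dimension $\nu'+k-1\ge\nu+2$. This proves the first assertion.

Since transversality holds for all larger $L$, the manifold $V_v^\pm$ is a deformation retract of the whole level $\{\Phi_v=\pm c\}$. Let $b=\pm c$. Contract $\eta_+$ to zero and move $\eta_-$ radially. This shows that $\{\Phi_v\le b\}$ is homotopy equivalent to
$$(S^{\nu-1}\times\mathbb R^k)\cup(D^\nu\times\{\psi_v\le b\})\ \simeq\ S^{\nu-1}*\{\psi_v\le b\},$$
where $*$ denotes the join. Likewise $\{\Phi_v\ge b\}\simeq S^{\nu'-1}*\{\psi_v\ge b\}$. The Mayer–Vietoris sequence of $\mathbb R^n$ now gives
$$H_{\nu+1}\{\Phi_v=b\}\cong\widetilde H_1\{\psi_v\le b\}\oplus\widetilde H_{\nu+1-\nu'}\{\psi_v\ge b\}.$$
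The last summand vanishes, since its degree is negative and the set is nonempty. Finally, $\{\psi_v\le c\}\simeq Z_v$, while $\{\psi_v\le-c\}$ is empty. ∎

Now fix $\lambda$ so large, and $(t,t')$ so small, that the compact sets $\Omega_v$ are disjoint in the original coordinates and $F$ is $C^2$-close to $\Phi_v$ on each of them.

The function $F$ is still critical along $Z_v$, with value zero. By $C^2$-closeness, $Z_v$ is a nondegenerate critical manifold of $F$, and $F$ has no other critical point in $\Omega_v\cap\{|F|\le c\}$. Moreover, its levels in $[-c,c]$ are transversal to $\partial\Omega_v$. Consequently
$$\Omega_v\cap\{F=b\}\cong V_v^{\operatorname{sign}b}\qquad\text{for }0<|b|\le c. \tag{8}$$

### 5.5. Recovering the signs

Take $g\in W$ with $g\ne\theta$ at every point of $S$, and put $\gamma=g(x)-w$. On $Z_v$, the function $\gamma$ equals the nonzero constant $\gamma_v=g(v)-\theta(v)$. For small $\varepsilon>0$, let $X_g\subset\mathbb{RP}^n$ be the real locus of the hypersurface $F=\varepsilon\gamma$.

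Outside the interiors of the $\Omega_v$, this locus is nonsingular. It is diffeomorphic there to the corresponding part $E$ of $\{F=0\}$, which does not depend on $g$.

Inside $\Omega_v$, consider the family of equations
$$F=\varepsilon\big((1-\tau)\gamma+\tau\gamma_v\big),\qquad0\le\tau\le1 .$$
At solutions near $Z_v$ we have $|F|\ge\varepsilon|\gamma_v|/2$. Since $Z_v$ is a nondegenerate critical manifold, $|\nabla F|\ge\text{const}\cdot\sqrt\varepsilon$ there. At the other solutions, $|\nabla F|$ is bounded below independently of $\varepsilon$. The gradient of the right side is $O(\varepsilon)$. So all members of the family are nonsingular, and they are transversal to $\partial\Omega_v$. By (8), $X_g\cap\Omega_v\cong V_v^{\operatorname{sign}\gamma_v}$.

By (F2), $X_g$ is diffeomorphic to the real locus of a nonsingular hypersurface of degree $d$. Lemma 10 and the Mayer–Vietoris sequence give
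$$H_{\nu+1}(X_g)\cong H_{\nu+1}(E)\oplus\bigoplus_{v\in S:\ g(v)>\theta(v)}H_1(Z_v).$$

Let $v\in S'$ and $p=\kappa(v)$. Since $p>q^m/2$, it divides no other nonzero value of $\kappa$. By (7), the order of the $p$-primary torsion of $H_{\nu+1}(X_g)$ equals that of $H_{\nu+1}(E)$ if $g(v)<\theta(v)$, and is $p^2$ times as large if $g(v)>\theta(v)$.

Thus different sign vectors on $S'$ give nonisomorphic homology groups. Since $m\sim n$, inequality (6) proves Proposition 7. ∎

## 6. Proofs of Theorem 2 and the corollaries

**Proof of Theorem 2.** Every sequence of pairs $(n,d)$ with $n\to\infty$ has a subsequence on which $d$ is constant or $d\to\infty$. So it suffices to treat these two cases.

If $d\to\infty$, then $\mu\to\infty$. Theorem 1 and (4) give
$$\log\mathsf A\le N\big(n\log\mu+O(n)\big)\sim N\log(\Delta/N).$$
Proposition 6 gives the matching lower bound for $\log\mathsf H$.

If $d$ is constant, then $N\log(\Delta/N)\sim N\log\Delta\sim n^{d+1}\log(d-1)/d!$, and Proposition 7 gives the lower bound. For the upper bound we use Milnor's theorem [Mi]: a real algebraic subset of $\mathbb R^{N+1}$ defined in degree at most $\delta$ has at most $\delta(2\delta-1)^N$ components. Let $\mathcal D$ be the product of the discriminants of a form and of its restriction to infinity. It has degree at most $2\Delta$. The set $\{\mathcal D\ne0\}$ is homeomorphic to $\{(f,t):t\mathcal D(f)=1\}$. Hence $\mathsf A\le(4\Delta+1)^{N+1}$, which is the required bound. ∎

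**Proof of Corollary 3.** For large $n$, the quantities $\log(\Delta/N)$ and $n\log\mu$ agree up to absolute constant factors. This follows from (4) when $d$ is large, and from $\log(\Delta/N)\sim n\log(d-1)$ when $d$ is bounded. So Theorem 2 settles all $n\ge n_0$.

For each of the finitely many $n<n_0$, the quantity $Nn\log\mu$ has order $d^n$. Theorem 1 and the lower bound in (1) settle all large $d$. For the finitely many remaining pairs it suffices to note that $\mathsf I(n,d)\ge2$. ∎

**Proof of Corollary 4.** Such a set is the real zero set of one nonnegative form $f$ of degree $2d$. By (F1) and Sard's theorem, for small $\varepsilon>0$ it is homotopy equivalent to $\{f\le\varepsilon|x|^{2d}\}$, and this is one of the two sides of a hypersurface of degree $2d$ without real singular points. So there are at most $2\,\mathsf D(n,2d)$ homotopy types, and Theorem 1 applies. ∎
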